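\documentclass[a4paper, british]{amsart}
\usepackage{amssymb, babel, mathrsfs, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{thm}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\supp}{supp}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}

\title{An exact criterion for pull-back of reflexive differential forms}
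\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\sigma$ be a holomorphic $p$-form on the smooth locus of a normal complex
  space $X$ of dimension $n$. We show that $\sigma$ can be pulled back
  functorially along all holomorphic maps, including those with image in the
  singular locus, if and only if it satisfies an explicit weighted $L^2$
  condition. No assumption is made on the singularities. In particular, every
  locally $L^{2(n-p+1)}$ form can be pulled back, and this exponent is optimal.

  The method recovers the pull-back theorems for klt and rational singularities
  without Hodge modules, and extends them to relative forms in flat families.
  The relative statement holds over a reduced base exactly when the base is
  weakly normal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and statement of main result}

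Let $X$ be a normal complex space of dimension $n$, and let $1\le p\le n$. A
\emph{reflexive $p$-form} on $X$ is a holomorphic $p$-form on $X_{\reg}$. These
forms are the sections of a coherent sheaf $\Omega^{[p]}_X$. The definition
gives no way to pull such a form back along a map whose image lies in
$X_{\sing}$, and in general this cannot be done. This paper determines when it
can.

\begin{defn}[Functorial forms]\label{def:fun}
  A reflexive $p$-form $\sigma$ on $X$ is \emph{functorial} if one can assign a
  holomorphic $p$-form $f^*\sigma$ on $Z$ to every holomorphic map $f:Z\to X$
  from a manifold, subject to two conditions.
  \begin{enumerate}
  \item The inclusion $X_{\reg}\to X$ is assigned the form $\sigma$.
  \item If $g:Z'\to Z$ is a map of manifolds, then
    $(f\circ g)^*\sigma=g^*(f^*\sigma)$.
  \end{enumerate}
\end{defn}

The assignment is unique if it exists. For algebraic forms on algebraic
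varieties, being functorial means being an h-differential in the sense of Huber
and J\"order \cite{HJ14}; see Section~\ref{sec:fun}.

\subsubsection*{Earlier work}

The known pull-back theorems impose conditions on the singularities.

\begin{thm}[Known sufficient conditions]\label{thm:known}
  All reflexive $p$-forms on $X$ are functorial in each of the following cases.
  \begin{enumerate}
  \item The space $X$ is an algebraic variety that underlies a klt pair,
    \cite[Thm.~1.3]{Keb13}.
  \item The space $X$ has rational singularities, \cite[Thm.~1.10]{KS21}.
  \item The space $X$ is algebraic, and a resolution $\pi:Y\to X$ satisfies
    $R^i\pi_*\sO_Y=0$ for $1\le i\le p$, \cite[Thm.~0.1]{AH24}. \qed
  \end{enumerate}
\end{thm}

A functorial form must extend to a resolution. This weaker property has been
studied in \cite{SS85, Fle88, GKKP11, KS21, Par23, Tig23}. Kebekus and Schnell
characterise it by $L^2$ conditions on $\sigma$ and $d\sigma$,
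\cite[Thm.~1.1]{KS21}. By a theorem of Hiatt, reproved in \cite[Sect.~2]{Bur26},
all forms on a resolution of a variety are functorial if the natural map from the
Du Bois complex $\underline{\Omega}^0_X$ to $R\pi_*\sO_Y$ is a
quasi-isomorphism. On arbitrary spaces, Barlet has shown that locally bounded
forms can be pulled back, \cite{Bar18}.

\subsubsection*{Main result}

We replace these sufficient conditions by one that is also necessary. Given
functions $s_1,\dots,s_N$ and a subset $K\subseteq\{1,\dots,N\}$, write
$|s|^2=\sum|s_i|^2$ and $ds_K=\bigwedge_{i\in K}ds_i$.

\begin{thm}[Criterion for the existence of pull-back]\label{thm:main}
  Let $X$ be any normal complex space of dimension $n$, and let $\sigma$ be a
  reflexive $p$-form on $X$. The following are equivalent.
  \begin{enumerate}
  \item The form $\sigma$ is functorial.
  \item For every submanifold $S\subseteq X_{\sing}$ with $\dim S<p$, every
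    $x\in S$ and every system of generators $s_1,\dots,s_N$ for the ideal of $S$
    at $x$, there is a neighbourhood $U\subseteq X$ of $x$ such that
    \begin{equation}\label{eq:crit}
      \int_{U_{\reg}}
      \frac{\bigl|(\sigma\wedge ds_K)\wedge\overline{(\sigma\wedge ds_K)}\bigr|}
      {|s|^{2(n-p)}}<\infty
      \qquad\text{for all $K$ with $|K|=n-p$.}
    \end{equation}
  \end{enumerate}
\end{thm}

\subsubsection*{Discussion of the main result}

Condition~\eqref{eq:crit} mentions neither a resolution nor the derivative
$d\sigma$. It excludes at once both obstructions found in
\cite[Sect.~1.2]{Keb13}: poles on a resolution, and non-zero restrictions to its
fibres. It also identifies the largest category on which the pull-back functor
of \cite{Keb13} exists.

\begin{cor}[The domain of the pull-back functor]\label{cor:cat}
  Let $\mathcal C_p$ be the class of normal spaces on which every local section
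  of $\Omega^{[p]}$ satisfies Condition~(2) of Theorem~\ref{thm:main}. Every
  holomorphic map $f:Z\to X$ of normal spaces with $X\in\mathcal C_p$ induces a
  morphism $f^*\Omega^{[p]}_X\to\Omega^{[p]}_Z$. These morphisms satisfy the
  composition law, agree with the usual pull-back on
  $Z_{\reg}\cap f^{-1}(X_{\reg})$, and are determined by these properties.

  Conversely, consider any class of normal spaces that contains all manifolds, is
  closed under passage to open subsets, and admits such morphisms. This class is
  contained in $\mathcal C_p$.
\end{cor}

For the next statement, embed $X$ locally into $\bC^N$ and use the Euclidean
metric to define the pointwise norm $|\sigma|$ and the volume form $dV$ on
$X_{\reg}$.

\begin{cor}[Integrable forms]\label{cor:Lb}
  Let $\sigma$ be a reflexive $p$-form on a normal space $X$ of dimension $n$.
  \begin{enumerate}
  \item If $0\in X$ is an isolated singularity, then $\sigma$ is functorial near
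    $0$ if and only if $|\sigma|^2\,|z|^{-2(n-p)}$ is integrable near $0$.
  \item If $|\sigma|^{2(n-p+1)}$ is integrable near every point of $X$, then
    $\sigma$ is functorial.
  \end{enumerate}
\end{cor}

Our second main result concerns families. Over a one-point base, it is Case~(2)
of Theorem~\ref{thm:known}.

\begin{thm}[Pull-back in families]\label{thm:fam}
  Let $B$ be a weakly normal complex space, and let $X\to B$ be a flat morphism
  whose fibres have rational singularities. Let $\sigma$ be a relative $p$-form
  on the open set where $X\to B$ is smooth. Let $Z\to B$ be smooth, and let
  $f:Z\to X$ be any morphism over $B$. Then there is a unique holomorphic
  relative $p$-form on $Z$ whose restriction to every fibre $Z_b$ equals
  $f_b^*\sigma_b$.
\end{thm}

The proof of Theorem~\ref{thm:fam} passes through a cohomological criterion.
Given a resolution $\pi:Y\to X$, use the Hodge filtration on the cohomology of
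its fibres to define
$$
N_q:=\bigl\{x\in X \,:\, F^qH^q\bigl(\pi^{-1}(x),\bC\bigr)\ne0\bigr\}.
$$

\begin{thm}[Cohomological criterion]\label{thm:coh}
  Let $X$ be normal. Assume that for all $1\le q\le p$, the set $N_q$ is
  contained in an analytic set of dimension less than $p-q$. Then every
  reflexive $p$-form that extends to $Y$ is functorial. If in addition
  $$
  \codim\supp R^i\pi_*\sO_Y\ge i+2\quad\text{for all }1\le i\le p,
  $$
  then every reflexive $p$-form is functorial.
\end{thm}

Lemma~\ref{lem:Nq} shows that $N_q\subseteq\supp R^q\pi_*\sO_Y$, so
Theorem~\ref{thm:coh} contains Theorem~\ref{thm:known}. It is a refinement, one
degree at a time, of the results of Arapura and Hiatt quoted above. The groups
$F^qH^q$ of fibres are also studied in \cite{Bur26}.

\subsection{Optimality of the results}

\begin{example}[The numerical bounds are sharp]\label{ex:cone}
  Let $1\le q\le p$, let $Q\subset\bP^{q+1}$ be a smooth hypersurface of degree
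  $q+2$, and let $C$ be the affine cone over $Q\times\bP^m$. A non-zero $q$-form
  on $Q$ induces a reflexive form $\tau$ on $C$. On $X=C\times\bC^{p-q}$,
  consider
  $$
  \sigma=\tau\wedge dt_1\wedge\dots\wedge dt_{p-q}.
  $$
  This form extends to the blow-up of $\{0\}\times\bC^{p-q}$, with non-zero
  restriction to the exceptional divisor. That divisor maps to a manifold of
  dimension less than $p$, so $\sigma$ is not functorial.

  For $m=1$, all hypotheses of Theorem~\ref{thm:coh} hold, except that
  $\dim N_q=p-q$. Next, given $p<n$, take $q=1$ and $m=n-p-1$. Then
  $\dim C=n-p+1$, and $|\tau|$ is homogeneous of degree $-1$. Hence $|\sigma|^a$
  is locally integrable for every $a<2(n-p+1)$, and the exponent in
  Corollary~\ref{cor:Lb} cannot be lowered. For $p=n\geq 2$, the same follows
  from the Poincar\'e residue on the cone over a smooth hypersurface of degree
  $n+1$ in $\bP^n$. That form has a pole on the blow-up, and its norm is
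  homogeneous of degree $-n$.
\end{example}

One might hope that the hypotheses of Theorem~\ref{thm:coh} become necessary once
forms of all degrees are required to be functorial. This is false. In fact, no
criterion that sees only the exceptional divisor and its normal bundle can
replace Theorem~\ref{thm:main}.

\begin{example}[The exceptional divisor does not decide]\label{ex:K3}
  Let $f=x_1^4+\dots+x_4^4$ and $g=x_1^2x_2^2x_3$, and let $Q\subset\bP^3$ be the
  K3 surface $f=0$. Let $a_1,a_2$ be coordinates on $\bP^1$, and let $r$ be the
  tautological section on the total space of $\sO_{\bP^1\times\bP^3}(-1,-1)$. For
  $\varepsilon\in\{0,1\}$, the hypersurface
  $$
  Y_\varepsilon=\{f+\varepsilon\, r a_1 g=0\}
  $$
  is smooth near $E=\{r=f=0\}=\bP^1\times Q$. In both cases, the conormal bundle
  of $E$ is $\sO_E(1,1)$. Contracting $E$ gives a germ $X_\varepsilon$ of a
  normal isolated fourfold singularity. It is not rational, because $N_2$ is not
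  empty. We claim that $X_1$ lies in $\mathcal C_p$ for every $p$, whereas
  $X_0\notin\mathcal C_2$.

  We have $N_q=\emptyset$ for positive $q\ne2$. Moreover, $R^3\pi_*\sO=0$ because
  $H^3(E,\sO_E(m,m))=0$ for $m\ge0$. Theorem~\ref{thm:coh} therefore settles
  $p=1,3,4$. Reflexive $2$-forms extend to $Y_\varepsilon$ by \cite{SS85}, or by
  Proposition~\ref{prop:key}. By Lemma~\ref{lem:desc}, they are functorial
  exactly if their restriction to $E$ is zero. On $Y_0$, this fails for the
  pull-back of the symplectic form of $Q$.

  Suppose that a $2$-form $\sigma$ near $E\subset Y_1$ has non-zero restriction
  to $E$. The part of $Y_1$ over $[1:0]\in\bP^1$ is the blow-up of the normal
  germ $X'=\{f+g=0\}\subset\bC^4$, with exceptional divisor $Q$. The Poincar\'e
  residue $\nu$ generates $\omega_{X'}$ and has a simple pole along $Q$. We have
  $\sigma|_Q=\kappa\cdot\Res_Q\nu$ with $\kappa\in\bC^*$. On $X'$, write $\sigma$
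  as the contraction of $\nu$ with a derivation $\delta$. Then
  $dx_i\wedge\sigma=\delta(x_i)\,\nu$. Dividing by $x_i$ and taking residues
  shows that $\delta(x_i)\equiv\kappa x_i$ modulo $\mathfrak m^2$. Lift $\delta$
  to $\bC^4$, so that $\delta(f+g)=u\cdot(f+g)$ for a function $u$. The terms of
  degree four give $u(0)=4\kappa$. The terms of degree five then give
  $\kappa g\in(x_1^3,\dots,x_4^3)$, which is false.
\end{example}

\begin{example}[Weak normality is necessary]\label{ex:wn}
  Let $B$ be any reduced germ that is not weakly normal. In characteristic zero,
  weak normality is seminormality, cf.~\cite{GT80}. There is thus a continuous
  function $t$ on $B$ that is not holomorphic, although $t^2$ and $t^3$ are.
  Consider
  $$
  X=\{x^2+y^3+z^5=t^{30}\}\subset\bC^3\times B,\qquad
  Z=\{u^2+v^3+w^5=1\}\times B,
  $$
  the morphism $f=(t^{15}u,\,t^{10}v,\,t^6w)$ and the relative form
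  $\sigma=dy\wedge dz/x$. The fibres of $X$ have at most Du Val singularities.
  For every $b\in B$, we have $f_b^*\sigma_b=t(b)\cdot dv\wedge dw/u$. These
  forms do not vary holomorphically, so Theorem~\ref{thm:fam} fails over $B$.
\end{example}

\subsection{Idea of proof and outline of paper}

Suppose that $X$ has an isolated singularity, resolved by an snc divisor
$E\subset Y$. A form is functorial if and only if its class in
$\Omega^p_Y(*E)/\Omega^p_Y(\log E)(-E)$ is zero. We call sections of this
quotient \emph{polar parts}. Locally on $E$, the products $\sigma\wedge ds_K$ can
miss the leading term of $\sigma$, because the forms $ds_i/s_i$ need not span the
logarithmic cotangent bundle. Part~\ref{part:1} shows that they cannot miss it
along all of $E$.

Three classical ideas enter. The combination of a cyclic cover with closedness of
logarithmic forms is Bogomolov's, \cite{Bog78}. The integration by parts in
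Section~\ref{sssec:stokes} is modelled on the Lelong--Jensen formula, and
Section~\ref{sssec:comp} on Demailly's comparison theorem for Lelong numbers,
\cite[Ch.~III]{Dem}.

Part~\ref{part:2} treats general singularities. As in \cite{GKKP11, Keb13}, we
project to a stratum and filter forms by the number of differentials that come
from it. The leading coefficient for this filtration need not be a form on the
transversal slice, but it is a polar part, and Part~\ref{part:1} applies to it.

\subsection{Notation and global conventions}

Complex spaces are reduced and, except in Theorem~\ref{thm:fam}, of pure
dimension. A \emph{submanifold} is a locally closed, smooth subspace. The empty
set has dimension $-\infty$. A \emph{resolution} is a projective bimeromorphic
morphism from a manifold. Our statements are local, and we shrink spaces without
further mention. A reflexive form defines a meromorphic form on every resolution,
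which we denote by the same symbol.

\part{Polar parts}\label{part:1}

\section{Polar parts and their order}

In this section, $Y$ is a manifold and $M=\sum m_jE_j$ is an effective divisor
with snc support $E=\sum E_j$. We write $\check\Omega^q_E$ for the sheaf of
K\"ahler differentials on $E$ modulo torsion.

\begin{fact}[{Forms on snc divisors, \cite[Prop.~1.5]{Fri83}, \cite[Sect.~3]{Keb13}}]\label{fact:snc}
  The sequence
  $$
  0\to\Omega^q_Y(\log E)(-E)\to\Omega^q_Y\to\bigoplus_j\Omega^q_{E_j}
  \to\bigoplus_{i<j}\Omega^q_{E_i\cap E_j}
  $$
  is exact, and the image of $\Omega^q_Y$ is $\check\Omega^q_E$. If $E$ is
  projective, then $H^0(E,\check\Omega^q_E)=F^qH^q(E,\bC)$. \qed
\end{fact}

\begin{defn}[Weight and order]
  Let $\varphi$ be a meromorphic $q$-form. Its \emph{weight} $w_j(\varphi)$ is
  the largest integer $w$ such that $\varphi$ lies in $\Omega^q_Y(\log E)(-wE_j)$
  at general points of $E_j$. Its \emph{order} is
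  $\ord\varphi:=\min_j w_j(\varphi)/m_j$.
\end{defn}

We have $\ord(\varphi\wedge\psi)\ge\ord\varphi+\ord\psi$ and
$\ord d\varphi\ge\ord\varphi$. Assume that $\varphi$ has no poles outside $E$.
Then $\ord\varphi\ge0$ means that $\varphi$ is logarithmic, and $\ord\varphi>0$
means that it lies in $\Omega^q_Y(\log E)(-E)$. If $\varphi$ has top degree and
$l$ is an integer, then $\ord\varphi>l$ means that $\varphi$ lies in
$\omega_Y(-lM)$.

\begin{lem}[Order and pull-back]\label{lem:ord}
  Let $\mu:Y'\to Y$ be a proper, generically finite surjection of manifolds such
  that $M'=\mu^*M$ has snc support $E'$. Along any component of $E'$ that
  dominates $E_j$, the ratio of the weight of $\mu^*\varphi$ to the multiplicity
  of $M'$ equals $w_j(\varphi)/m_j$. If $\varphi$ has no poles outside $E$, then
  $\ord\mu^*\varphi=\ord\varphi$.
\end{lem}
\begin{proof}
  At a general point of a dominating component, $\mu$ has the form
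  $(z_1^e,z_2,\dots)$ and identifies the logarithmic cotangent bundles. Weight
  and multiplicity are thus both multiplied by $e$. For the second claim, write
  $\varphi$ locally as $\prod z_j^{w_j}$ times a logarithmic form. Logarithmic
  forms pull back to logarithmic forms, and
  $\mu^*(\sum w_jE_j)\ge\ord(\varphi)\cdot M'$.
\end{proof}

\begin{defn}[Polar parts]
  A \emph{polar part of degree $q$} is a global section of
  $$
  \sP^q:=\Omega^q_Y(*E)\big/\Omega^q_Y(\log E)(-E).
  $$
  It \emph{has no poles} if it lies in the subsheaf $\check\Omega^q_E$.
\end{defn}

\begin{rem}[Computing with polar parts]
  We compute with local representatives. Two of them differ by a form of positive
  order. A non-zero polar part $\tau$ therefore has a well-defined order
  $\ord\tau\le0$. Likewise, $d\tau$ is a well-defined polar part, and the
  assertion ``$\ord(\tau\wedge\psi)>\nu$'' is meaningful whenever
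  $\nu\le\ord\psi$.
\end{rem}

\section{Polar parts along a fibre of a resolution}

\begin{setting}[A fibre of a resolution]\label{set:fibre}
  Let $(X,x)$ be a germ of dimension $c\ge2$, not necessarily normal or with an
  isolated singularity. Let $s_1,\dots,s_N$ be functions whose only common zero
  is $x$, and let $W$ be their linear span. Let $\pi:Y\to X$ be a resolution on
  which the $s_i$ generate $\sO_Y(-M)$, where $M=\sum m_jE_j$ has snc support
  $E=\pi^{-1}(x)$.
\end{setting}

The $E_j$ are projective, and $\ord ds\ge1$ for all $s\in W$. By Bertini's
theorem, a general $s\in W$ has divisor $M+H$, where $E+H$ is a reduced snc
divisor.

\begin{prop}[Structure of polar parts]\label{prop:key}
  In Setting~\ref{set:fibre}, let $\tau\ne0$ be a polar part of degree $q$ and
  order $\lambda$. Set $l:=c-q$.
  \begin{enumerate}
  \item There is a set $K$ with $|K|=l$ and $\ord(\tau\wedge ds_K)=\lambda+l$.
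  \item If $q\le c-2$, then $\tau$ has no poles.
  \item If $q\ge c-1$, then $H^{c-1}(G,\sO_G)\ne0$ for some effective divisor $G$
    supported on $E$.
  \end{enumerate}
\end{prop}

We deduce this from the logarithmic case.

\begin{lem}[Logarithmic polar parts]\label{lem:log}
  In Setting~\ref{set:fibre}, let $\tau$ be a polar part of degree $q$ and order
  zero. Set $l:=c-q$.
  \begin{enumerate}
  \item The polar part $d\tau$ is zero.
  \item If $l\ge1$, then $\tau$ has no poles.
  \item There is a set $K$ with $|K|=l$ and $\ord(\tau\wedge ds_K)=l$.
  \end{enumerate}
\end{lem}

\subsection{Proof of Lemma~\ref*{lem:log}}

\subsubsection{Simplification}

All three statements can be checked after blowing up $Y$, by Lemma~\ref{lem:ord}.
We may therefore assume that there is an effective divisor $A$, with snc support
containing $E$, such that $-A$ is $\pi$-ample. Indeed, since $\pi$ is
bimeromorphic, the inverse of a $\pi$-ample bundle is given by an effective
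divisor near $E$. Add $M$ to it, pull back to a log resolution, and add a
relatively anti-ample exceptional divisor to a large multiple of the result.

Choose a metric on $\sO_Y(A)$ whose curvature is $-\theta$, for a K\"ahler form
$\theta$. Let $u$ be the logarithm of the squared norm of the canonical section.
Then $u\to-\infty$ along $A$, and $dd^cu=\theta$ outside $A$.

\subsubsection{Closedness}

Let $s\in W$ be general. The residues $\Res_{E_j}\tau$ and
$\Res_{E_j}(\dlog s\wedge\tau)$ are global forms on the projective manifold
$E_j$, with logarithmic poles along an snc divisor. They are closed by
\cite[Cor.~3.2.14]{Del71}. Hence both $d\tau$ and $\dlog s\wedge d\tau$ have
residue zero along $E_j$.

Near a general point of $E_j$, use $z=s^{1/m_j}$ as a coordinate and write
$d\tau=\dlog z\wedge\varphi_1+\varphi_2$, where the $\varphi_i$ do not involve
$dz$. The two residues are $\varphi_1|_{E_j}$ and $m_j\varphi_2|_{E_j}$. Thus
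$w_j(d\tau)>0$ for all $j$, which proves~(1).

\subsubsection{Absence of poles}\label{sssec:stokes}

Glue local representatives of $\tau$ by a partition of unity. Since $E$ is
compact, this gives a compactly supported $C^\infty$ section $\hat\tau$ of the
bundle $\Omega^q_Y(\log E)$. Near a point of $E$, we have
$\hat\tau=\tau_0+e\gamma$. Here $\tau_0$ is a local representative, $e$ is a
reduced equation of $E$, and $\gamma$ is a $C^\infty$ section of
$\Omega^q_Y(\log E)$. By~(1), the form $d\hat\tau$ is $e$ times a $C^\infty$ form
with logarithmic poles along $E$.

Set $\Theta:=i^{q^2}\hat\tau\wedge\overline{\hat\tau}$. In coordinates where
$\supp A=\{z_1\cdots z_a=0\}$, the coefficient of the top-degree form
$$
\Psi:=d\Theta\wedge d^cu\wedge\theta^{l-1}
$$
is $O(|z_1\cdots z_a|^{-1})$. To see this, note that a component of $E$
contributes at most $|z_j|^{-2}$, and that every term carries a factor $e$ or
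$\bar e$. Any other component of $A$ contributes only through $d^cu$, and hence
at most $|z_j|^{-1}$. So $\Psi$ is integrable.

Let $\rho$ be a smooth non-decreasing function that is $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$. Apply Stokes' theorem to
$\rho(u+R)\,\Theta\wedge d^cu\wedge\theta^{l-1}$. This gives
$$
\int\rho(u+R)\,\Theta\wedge\theta^l
+\int\rho'(u+R)\,\Theta\wedge du\wedge d^cu\wedge\theta^{l-1}
=-\int\rho(u+R)\,\Psi .
$$
Both integrands on the left are non-negative, and the right side is bounded as
$R\to\infty$. So $\hat\tau$ is square integrable for the metric $\theta$. As
$e\gamma$ is bounded, $\tau_0$ is locally square integrable, and hence
holomorphic. This proves~(2).

\subsubsection{Comparison of intersection numbers}\label{sssec:comp}

Statement~(3) is trivial for $l=0$. Let $l\ge1$, and suppose that
$\ord(\tau\wedge ds_K)>l$ whenever $|K|=l$. By~(2), $\tau$ is given by
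holomorphic forms $\tau_j$ on the $E_j$ that agree on the intersections. The
forms $\Theta_j:=i^{q^2}\tau_j\wedge\overline{\tau_j}$ are closed and positive.
For a divisor $G=\sum g_jE_j$ and arbitrary divisors $L_i$ on $Y$, define
$$
[G;L_1,\dots,L_{l-1}]:=\sum_j g_j\int_{E_j}
\Theta_j\wedge c_1(L_1)\wedge\dots\wedge c_1(L_{l-1}).
$$
The bundles $\sO_Y(-A)$ and $\sO_Y(-M)$ are semipositive. So this number is
non-negative if $G$ is effective and each $L_i$ is $-A$ or $-M$. Consider
$$
a_i:=[M;\underbrace{-A,\dots,-A}_{i},\underbrace{-M,\dots,-M}_{l-1-i}]\ge0,
\qquad 0\le i\le l-1.
$$

We first show that $a_0=0$. Let $g_0,\dots,g_{l-1}\in W$, with $g_0$ general. By
assumption, the form
$$
g_0^{-l}\,\tau\wedge dg_0\wedge\dots\wedge dg_{l-1}
=\tau\wedge\dlog g_0\wedge d(g_1/g_0)\wedge\dots\wedge d(g_{l-1}/g_0)
$$
has positive order. Its residue along $E_j$ is therefore zero, which says that
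$\tau_j\wedge d(g_1/g_0)\wedge\dots\wedge d(g_{l-1}/g_0)=0$. Represent $c_1(-M)$
by the pull-back of the Fubini--Study form under $[s_1:\dots:s_N]$. The
integrands in $a_0$ then vanish.

Next, write $A=A'+A''$, where $A'$ is supported on $E$ and $A''$ has no component
in $E$. Choose $C$ with $A'\le CM$. Let $\mathbf L$ be any list of $l-2$
divisors, each equal to $-A$ or $-M$. For $i\ne j$, both $[E_i;E_j,\mathbf L]$
and $[E_j;E_i,\mathbf L]$ are given by the same integral over $E_i\cap E_j$.
Also, $[M;A'',\mathbf L]\ge0$, because it is a sum of integrals of non-negative
forms over the effective cycles $A''\cap E_j$. Therefore
$$
[M;-A,\mathbf L]\le[M;-A',\mathbf L]=[A';-M,\mathbf L]\le C\,[M;-M,\mathbf L].
$$
This shows that $a_{i+1}\le Ca_i$, and hence that $a_{l-1}=0$. Since $c_1(-A)$ is
represented by the K\"ahler form $\theta$, all $\tau_j$ vanish. Then $\tau=0$, a
contradiction. Lemma~\ref{lem:log} follows. \qed

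\subsection{Proof of Proposition~\ref*{prop:key}}

Write $\lambda=-a/b$ with integers $a\ge0$ and $b\ge1$, and let $s\in W$ be
general. Let $\mu:Y'\to Y$ be obtained by resolving the cover
$\{z^b=s\}\subset Y\times\bC$, such that $\mu^{-1}(E)$ is snc. Then $Y'$ is a
resolution of the germ $\{z^b=s\}\subset X\times\bC$. With the same functions
$s_i$, we are again in Setting~\ref{set:fibre}.

Along each component of $\mu^{-1}(E)$, the function $z^a$ vanishes to order
$-\lambda$ times the multiplicity of $\mu^*M$. By Lemma~\ref{lem:ord},
$\tau':=z^a\mu^*\tau$ is a polar part of order zero. Likewise, if all products
$\tau\wedge ds_K$ had order greater than $\lambda+l$, then all $\tau'\wedge ds_K$
would have order greater than $l$. Lemma~\ref{lem:log}(3) excludes this, which
proves~(1).

We have $d\tau'=z^a\mu^*(d\tau-\lambda\dlog s\wedge\tau)$. Lemma~\ref{lem:log}(1)
and the first part of Lemma~\ref{lem:ord} thus give
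\begin{equation}\label{eq:twist}
  \ord\bigl(d\tau-\lambda\dlog s\wedge\tau\bigr)>\lambda
  \qquad\text{for general }s\in W.
\end{equation}

To prove~(2), let $l\ge2$ and suppose that $\lambda<0$. Subtract the
relations~\eqref{eq:twist} for two general elements $s,s'\in W$, and multiply by
$\dlog s'$. We find that $\ord(ds\wedge ds'\wedge\tau)>\lambda+2$. By
bilinearity, this holds for all $s,s'\in W$, contradicting~(1). So $\lambda=0$,
and Lemma~\ref{lem:log}(2) applies.

To prove~(3), assume first that $q=c$. Then $\tau$ is a non-zero section of
$\omega_Y(G)/\omega_Y=\omega_G$ for some $G$, and Serre duality gives the claim.
Now let $q=c-1$. If $\lambda=0$, then $\tau$ has no poles and gives a non-zero
section of some $\omega_{E_j}$, so that $G=E_j$ will do. If $\lambda<0$, then~(1)
shows that $\dlog s\wedge\tau$ has order $\lambda$ for general $s$.
By~\eqref{eq:twist}, $d\tau$ is then a non-zero polar part of degree $c$, and the
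first case applies. \qed

\part{Pull-back properties of reflexive differentials on normal spaces}\label{part:2}

\section{Elementary properties of functorial forms}\label{sec:fun}

For algebraic varieties, the material of this section is contained in
\cite[Sects.~6--7]{Keb13} and \cite{HJ14}. We include the arguments for complex
spaces.

\begin{lem}[Testing holomorphy after a surjection]\label{lem:reg}
  Let $g:V\to Z$ be a proper surjection of connected manifolds. Let $\varphi$ be
  a holomorphic form on the complement of a proper analytic subset of $Z$. If
  $g^*\varphi$ extends to $V$, then $\varphi$ extends to $Z$.
\end{lem}
\begin{proof}
  By Hartogs' theorem, it suffices to extend across general points of a prime
  divisor $D$. Near a general point of a component of $g^{-1}(D)$ that dominates
  $D$, there are coordinates in which $g=(w_1^m,w_2,\dots,w_{\dim Z})$. Pull back
  the Laurent expansion of $\varphi$ in $z_1$. Any term with negative exponent
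  gives a term with negative exponent, even if it involves $dz_1$. So no such
  terms occur.
\end{proof}

\begin{lem}[Descent from a resolution]\label{lem:desc}
  Let $\pi:Y\to X$ be a resolution of a normal space. A reflexive form $\sigma$
  is functorial if and only if it is holomorphic on $Y$ and
  $a^*\sigma=b^*\sigma$ for all maps $a,b:V\to Y$ from manifolds with
  $\pi a=\pi b$. The pull-backs $f^*\sigma$ are then unique.
\end{lem}
\begin{proof}
  Necessity is immediate from Definition~\ref{def:fun}. Conversely, let
  $f:Z\to X$ be a map from a connected manifold. Resolving a suitable component
  of $Z\times_XY$, we find a proper surjection $g:V\to Z$ and a map $a:V\to Y$
  with $\pi a=fg$. Away from its critical values, $g$ has local sections
  $\varsigma$. By hypothesis, the forms $(a\varsigma)^*\sigma$ glue to a form
  whose pull-back under $g$ is $a^*\sigma$. By Lemma~\ref{lem:reg}, this form
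  extends to $Z$. Call it $f^*\sigma$.

  We claim that for all maps $h:V'\to Z$ and $b:V'\to Y$ from a manifold with
  $fh=\pi b$, we have
  \begin{equation}\label{eq:char}
    h^*(f^*\sigma)=b^*\sigma.
  \end{equation}
  Pull-back under a surjection of manifolds is injective. We may therefore
  replace $V'$ by a resolution of a suitable component of $V'\times_ZV$, and
  assume that $h=gh'$. Then $h^*(f^*\sigma)=(ah')^*\sigma=b^*\sigma$, as claimed.

  Property~\eqref{eq:char} determines $f^*\sigma$, and every assignment as in
  Definition~\ref{def:fun} has this property. This gives uniqueness. If
  $g':Z'\to Z$ is a map of manifolds, then $g'^*(f^*\sigma)$
  satisfies~\eqref{eq:char} for the map $fg'$. This gives the composition law.
\end{proof}

\begin{rem}[The sheaf of functorial forms]\label{rem:sheaf}
  It suffices to test the condition of Lemma~\ref{lem:desc} on a resolution $R$
  of the components of $Y\times_XY$, because every pair $(a,b)$ lifts to $R$
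  after a surjection. Functorial forms are therefore the kernel of a morphism
  from $\pi_*\Omega^p_Y$ to the direct image of $\Omega^p_R$. In the algebraic
  case, this kernel is the sheaf of h-differentials, \cite{HJ14}. Since it is
  coherent, the points near which a given $\sigma$ is not functorial form a
  closed analytic subset of $X_{\sing}$.

  By~\eqref{eq:char}, pull-back is $\sO_X$-linear, extends the pull-back of
  K\"ahler differentials, and commutes with wedge products and with $d$.
\end{rem}

\section{Preparation for the proof of Theorem~\ref*{thm:main}}

\subsection{Projection to a stratum}

\begin{setting}[A neighbourhood of a stratum]\label{set:strat}
  Let $X$ be normal of dimension $n$. Let $T\subset X$ be a closed submanifold of
  dimension $d$ and codimension $c\ge2$, whose ideal is generated by
  $s_1,\dots,s_N$. Let $t=(t_1,\dots,t_d):X\to\Delta$ be a map to a polydisc that
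  restricts to an isomorphism on $T$. Let $\pi:Y\to X$ be a resolution on which
  the $s_i$ generate $\sO_Y(-M)$, and set $E=\supp M$. Assume that $E$ and the
  exceptional set are contained in an snc divisor $D$, and that $t\pi$ is a
  submersion on $Y$ and on all intersections of components of $D$.
\end{setting}

For $b\in\Delta$, let $X_b$, $Y_b$ and $E_b$ be the fibres over $b$, and let
$x_b$ be the point of $T$ over $b$. Since $Y_b\setminus D$ is dense in $Y_b$, the
map $Y_b\to X_b$ is a resolution. At $x_b$, it is as in Setting~\ref{set:fibre}.
The divisor $E_b=\pi^{-1}(x_b)$ is connected, because $X$ is normal.

\begin{construction}\label{cons}
  Let $\Sigma\ne\emptyset$ be an analytic subset of codimension at least two in a
  normal space $X$. Shrink $X$ around a smooth point of $\Sigma$ and set
  $T:=\Sigma$. Starting from any given resolution, blow up smooth centres until
  $M$ and $D$ exist. If a non-zero function is given, we can arrange that $D$
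  contains its zero set.

  Those intersections of components of $D$ that lie in $E$ are proper over $T$.
  Choose a point of $T$ that is not a critical value for any of them, and extend
  local coordinates of $T$ to functions $t_i$ on $X$. The submersion conditions
  hold along the fibre over this point, and hence over a neighbourhood of it. We
  are then in Setting~\ref{set:strat}. In doing so, we can make $T$ avoid any
  given analytic set of dimension less than $d$.
\end{construction}

\subsection{The leading coefficient of a polar part}

In Setting~\ref{set:strat}, call a polar part on $Y$ \emph{basic} if it is the
class of $(t\pi)^*\varphi$ for a holomorphic form $\varphi$ on $\Delta$.

\begin{lem}[Basic polar parts are no obstruction]\label{lem:basic}
  In Setting~\ref{set:strat}, let $\sigma$ be a reflexive form that is functorial
  on $X\setminus T$. Then $\sigma$ defines a polar part on $Y$. If this polar
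  part is basic, then $\sigma$ is functorial.
\end{lem}
\begin{proof}
  The form $\sigma$ is holomorphic on $Y\setminus E$, which gives the first
  claim. If its polar part is basic, then $\sigma-(t\pi)^*\varphi$ is holomorphic
  on $Y$ and restricts to zero on every $E_j$. Let $a,b:V\to Y$ be as in
  Lemma~\ref{lem:desc}, with $V$ connected. If $\pi a(V)\not\subseteq T$, then
  $a^*\sigma=b^*\sigma$ holds on a dense open set, and hence everywhere.
  Otherwise, each of $a$ and $b$ maps into a component of $E$, and both
  pull-backs equal $(t\pi a)^*\varphi$.
\end{proof}

\begin{lem}[Leading coefficient]\label{lem:lead}
  In Setting~\ref{set:strat}, let $\beta$ be a polar part of degree $p$ that is
  not basic. Then there are a number $q$ with
  $\max(1,p-d)\le q\le\min(p,c)$, a set $I\subseteq\{1,\dots,d\}$ with
  $|I|=d-p+q$, a point $b\in\Delta$ and a non-zero polar part $\tau$ of degree
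  $q$ on $Y_b$ with the following properties.
  \begin{enumerate}
  \item If $\beta$ has no poles, then $\tau$ has no poles.
  \item If $|K|=c-q$ and $\ord(\beta\wedge dt_I\wedge ds_K)>c-q$, then
    $\ord(\tau\wedge ds_K)>c-q$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Locally on $Y$, there are coordinates $t_1,\dots,t_d,z_1,\dots,z_c$ in which
  $E$ is defined by a product of some of the $z_i$. Write
  $\beta=\sum_J dt_J\wedge\beta_J$, where the $\beta_J$ involve only the $dz_i$.
  This decomposition respects the subsheaf $\Omega^p_Y(\log E)(-E)$. Let $r$ be
  the smallest size of a set $J$ for which $\beta_J$ has order at most zero
  somewhere. Fix such a set $J$, and put $q:=p-r$. The filtration by the number
  of factors $dt_i$ does not depend on the coordinates. The coefficients with $r$
  such factors therefore glue to global sections of
  $$
  \Omega^q_{Y/\Delta}(*E)\big/\Omega^q_{Y/\Delta}(\log E)(-E).
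  $$
  These sections restrict to polar parts on every $Y_b$.

  Suppose that $q=0$. By Proposition~\ref{prop:key}(2), the restrictions have no
  poles. Each coefficient is then a holomorphic function on $E$. It is constant
  on the compact connected fibres $E_b$. Since the maps $E_j\to\Delta$ are
  surjective submersions, it comes from a holomorphic function on $\Delta$. So
  $\beta$ is basic, contrary to assumption.

  Hence $q\ge1$. Choose $b$ with $\tau:=\beta_J|_{Y_b}\ne0$, and let $I$ be the
  complement of $J$. Property~(1) is clear. In the product $\beta\wedge dt_I$,
  only the terms $dt_{J'}\wedge\beta_{J'}$ with $J'\subseteq J$ survive, and
  those with $J'\ne J$ have positive order. The hypothesis of~(2) thus says that
  the relative form $\beta_J\wedge ds_K$ lies in $\omega_{Y/\Delta}(-(c-q)M)$.
  Restricting to $Y_b$ gives~(2).
\end{proof}

\section{Proof of Theorem~\ref*{thm:main} and of its corollaries}

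\subsection{Proof of Theorem~\ref*{thm:main}: necessity}

Let $\sigma$ be functorial. Choose a resolution $Y$ on which the $s_i$ generate
$\sO_Y(-M)$, where $M$ has snc support $E$. Each $E_j$ maps to the manifold $S$,
which carries no non-zero $p$-forms. By the composition law, $\sigma$ restricts
to zero on $E_j$. Fact~\ref{fact:snc} gives $\ord\sigma>0$, so that
$\sigma\wedge ds_K$ lies in $\omega_Y(-(n-p)M)$. The integrand
in~\eqref{eq:crit} is therefore locally bounded on $Y$. \qed

\subsection{Proof of Theorem~\ref*{thm:main}: sufficiency}

Assume Condition~(2), and suppose that the set $\Sigma\subseteq X_{\sing}$ where
$\sigma$ is not functorial is non-empty. By Remark~\ref{rem:sheaf} and
Construction~\ref{cons}, we may assume that we are in Setting~\ref{set:strat},
with $T=\Sigma$. By Lemma~\ref{lem:basic}, the polar part of $\sigma$ is not
basic. Let $q$, $I$ and $\tau$ be given by Lemma~\ref{lem:lead}, and set
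$l:=c-q$. Observe that $|I|+l=n-p$. We claim that
$$
\alpha:=\sigma\wedge dt_I\wedge ds_K\quad\text{lies in }\omega_Y(-lM),
\quad\text{for all $K$ with }|K|=l.
$$

We may assume that $\alpha\ne0$. Let $y$ be a general point of $E_j$, and centre
the coordinates $t_i$ at $\pi(y)$. The submanifold
$$
S:=T\cap\{t_i=0\text{ for all }i\in I\}
$$
has dimension $p-q<p$. Its ideal is generated by the $s_i$ and by the $t_i$ with
$i\in I$. By Condition~(2), the form
$|\alpha\wedge\bar\alpha|\cdot(|s|^2+|t_I|^2)^{-(n-p)}$ is integrable near $y$.

Complete the $t_i$ to coordinates at $y$, one of which is an equation $z$ for
$E_j$. Then $|s|$ is comparable to $|z|^{m_j}$, and $\alpha$ is $z^\nu$ times a
generator of $\omega_Y$, for some integer $\nu$. Restrict the integral to the
region $|t_I|\le|z|^{m_j}$ and integrate over the variables $t_I$ first. It
follows that
$$
|z|^{2\nu+2m_j|I|-2m_j(n-p)}=|z|^{2(\nu-m_jl)}
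$$
is integrable near $0\in\bC$. So $\nu\ge m_jl$, which proves the claim.

Lemma~\ref{lem:lead}(2) now gives $\ord(\tau\wedge ds_K)>l$ for all $K$ with
$|K|=l$. Since $\ord\tau\le0$, this contradicts
Proposition~\ref{prop:key}(1). \qed

\subsection{Proof of Corollary~\ref*{cor:cat}}

By Theorem~\ref{thm:main}, $X$ lies in $\mathcal C_p$ if and only if all its
local reflexive $p$-forms are functorial. Define the pull-back of $\sigma$ to a
normal space $Z$ as $(f|_{Z_{\reg}})^*\sigma$. This form is again functorial, by
the assignment $g\mapsto(fg)^*\sigma$. The composition law and uniqueness follow
from the uniqueness statement in Lemma~\ref{lem:desc}, and linearity from
Remark~\ref{rem:sheaf}. Conversely, given a system of pull-back morphisms, its
restriction to maps from manifolds satisfies Definition~\ref{def:fun}. \qed

\subsection{Proof of Corollary~\ref*{cor:Lb}}

Set $k:=n-p$. The sum of the numerators in~\eqref{eq:crit} is bounded by a
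constant times $|\sigma|^2dV$. If the $s_i$ are the coordinates of $\bC^N$, it
equals a positive constant times $|\sigma|^2dV$. This proves~(1).

Statement~(2) is now clear for $k=0$, so let $k\geq 1$. Choose a resolution on
which the coefficients of the forms $\sigma\wedge dz_K$ generate a fractional
monomial ideal that is locally principal, and likewise for the $n$-forms $dz_L$.
There, $|\sigma|^adV$ is comparable to the absolute value of a monomial whose
exponents are affine functions of $a$. Local integrability is thus an open
condition on $a$, and it holds for some $a>2(k+1)$.

Let $S$ be as in Theorem~\ref{thm:main}, of dimension $e\le p-1$. Locally, $|s|$
is comparable to the distance from $S$. The set $\{|s|<r\}$ is covered by
$O(r^{-2e})$ balls of radius $O(r)$. By Lelong's monotonicity theorem,
\cite[Ch.~III, \S5]{Dem}, each of these meets $X$ in volume $O(r^{2n})$. Since
$n-e\ge k+1$, the function $|s|^{-2\gamma}$ is locally integrable for all
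$\gamma<k+1$. The inequality $a>2(k+1)$ is equivalent to $ka/(a-2)<k+1$.
H\"older's inequality therefore shows that $|\sigma|^2|s|^{-2k}$ is locally
integrable, and Theorem~\ref{thm:main} applies. \qed

\section{Proof of Theorem~\ref*{thm:coh}}

The second half of the following lemma is Namikawa's argument,
\cite[Lem.~1.2]{Nam01}.

\begin{lem}[The sets $N_q$]\label{lem:Nq}
  Let $q\ge1$. The set $N_q$ does not change if $Y$ is blown up along a
  submanifold. It is contained in $\supp R^q\pi_*\sO_Y$.
\end{lem}
\begin{proof}
  Let $C$ be the centre, let $F=\pi^{-1}(x)$, and let $F'$ and $P$ be the
  preimages of $F$ and of $F\cap C$ in the blow-up. The constant sheaf on $Y$ is
  a direct summand of the derived direct image of the constant sheaf on the
  blow-up. By proper base change, $H^q(F)\to H^q(F')$ is thus injective. The
  Mayer--Vietoris sequence embeds its cokernel into $H^q(P)/H^q(F\cap C)$. As $P$
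  is a projective bundle, this quotient is a sum of mixed Hodge structures
  $H^{q-2i}(F\cap C)(-i)$ with $i\ge1$, on which $F^q$ vanishes. The first claim
  follows by strictness.

  For the second claim, we may now assume that $F$ is an snc divisor. By
  Fact~\ref{fact:snc}, a non-zero class in $F^qH^q(F)$ restricts to a non-zero
  holomorphic form on some component $F_j$. The conjugate class lies in
  $H^q(F,\bC)=(R^q\pi_*\bC)_x$ and has non-zero image in $H^q(F_j,\sO_{F_j})$.
  The map in question factors through $(R^q\pi_*\sO_Y)_x$.
\end{proof}

\begin{prop}[Criterion for polar parts to be basic]\label{prop:basic}
  In Setting~\ref{set:strat}, assume that $T\cap N_q=\emptyset$ for
  $\max(1,p-d)\le q\le p$. Then every polar part of degree $p$ without poles is
  basic. If in addition $c>p+1$, or if $R^{c-1}\pi_*\sO_Y$ vanishes along $T$,
  then every polar part of degree $p$ is basic.
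\end{prop}
\begin{proof}
  Suppose that $\beta$ is not basic, and take $q$, $b$ and $\tau$ from
  Lemma~\ref{lem:lead}. By assumption and Fact~\ref{fact:snc},
  $H^0(E_b,\check\Omega^q_{E_b})=0$. So $\tau$ has poles, and hence so does
  $\beta$. This proves the first claim.

  Proposition~\ref{prop:key} now shows that $c-1\le q\le p$, and that
  $H^{c-1}(G,\sO_G)\ne0$ for a divisor $G\subset Y_b$ supported on $E_b$. The
  fibre $\pi^{-1}(x_b)$ has dimension $c-1$, so this group is a quotient of
  $(R^{c-1}\pi_*\sO_Y)_{x_b}$. The second claim follows.
\end{proof}

To prove Theorem~\ref{thm:coh}, suppose that $\sigma$ is not functorial. Apply
Construction~\ref{cons} to the set where it is not, starting from the given
resolution. The blow-ups change neither the sets $N_q$ nor the sheaves
$R^i\pi_*\sO_Y$. For $q\ge p-d$, the set $N_q$ lies in an analytic set of
dimension less than $d$, so we can make $T$ avoid it. Under the additional
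hypothesis, and if $c\le p+1$, we can also make $T$ avoid the support of
$R^{c-1}\pi_*\sO_Y$. In both cases of the theorem, Proposition~\ref{prop:basic}
shows that the polar part of $\sigma$ is basic. This contradicts
Lemma~\ref{lem:basic}. \qed

\section{Proof of Theorem~\ref*{thm:fam}}

\subsection{Restriction to a fibre}

Let $h$ be a holomorphic function on a normal space $X$ whose fibre $X_0=\{h=0\}$
is a reduced, normal divisor. Let $\alpha$ be a reflexive form with
$dh\wedge\alpha=0$. Near a smooth point of $X_0$, we can write
$\alpha=dh\wedge\gamma$. The restrictions $\gamma|_{X_0}$ glue to a reflexive
form $\alpha_0$ on $X_0$.

\begin{lem}[Pull-back commutes with restriction to a fibre]\label{lem:res}
  Assume that $X$ and $X_0$ have rational singularities and that
  $\deg\alpha\ge2$. Let $f:Z\to X$ be a map from a manifold such that $hf$ is a
  submersion, and let $f_0:Z_0\to X_0$ be the induced map of fibres. Then
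  $(f^*\alpha)_0=f_0^*(\alpha_0)$.
\end{lem}
\begin{proof}
  Both $\alpha$ and $\alpha_0$ are functorial, by Theorem~\ref{thm:coh}. Consider
  more generally any map $f:Z\to X$ from a manifold for which the zero set $Z_0$
  of $hf$ is an snc divisor. The pull-backs of $\alpha_0$ to the components of
  $Z_0$ agree on the intersections. By Fact~\ref{fact:snc}, they are locally the
  restrictions of one holomorphic form $\eta$ on $Z$. Set
  $$
  \delta(f):=\frac{f^*\alpha}{hf}-\dlog(hf)\wedge\eta .
  $$
  A different choice of $\eta$ changes $\delta(f)$ by a section of
  $\Omega^\bullet_Z(\log Z_0)(-Z_0)$. If $hf$ is a submersion, then $\delta(f)$
  is logarithmic, with residue $(f^*\alpha)_0-f_0^*(\alpha_0)$. It therefore
  suffices to prove that $\delta(f)$ is always holomorphic.

  If this holds for one resolution $\pi$, then it holds for all $f$. Indeed,
  choose a proper surjection $g:V\to Z$ and a map $a$ with $\pi a=fg$, such that
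  $V_0$ is snc. Both $g^*\delta(f)$ and $a^*\delta(\pi)$ are valid choices for
  $\delta(fg)$. So $g^*\delta(f)$ is holomorphic, and Lemma~\ref{lem:reg}
  applies.

  This argument is local on $X$. The image $\Sigma\subseteq X_0$ of the polar set
  of $\delta(\pi)$ is thus independent of $\pi$. It contains no smooth point of
  $X_0$, because we can take $\pi$ to be the identity there. Suppose that
  $\Sigma\ne\emptyset$, and apply Construction~\ref{cons} to $\Sigma$ and $h$.
  The poles of $\delta(\pi)$ lie in $E\subseteq Y_0$. Its ambiguity is
  holomorphic and restricts to zero on every $E_j$. So $\delta(\pi)$ defines a
  polar part along $E$. By Lemma~\ref{lem:Nq} and Proposition~\ref{prop:basic},
  this polar part is basic. Then $\delta(\pi)$ is holomorphic, a contradiction.
\end{proof}

\subsection{The case of a smooth base}

Uniqueness in Theorem~\ref{thm:fam} is clear, because $B$ is reduced. Existence
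is therefore a local question. Assume that $B$ is smooth, with coordinates
$h_1,\dots,h_m$. We use Elkik's theorem: a space has rational singularities near
any Cartier divisor that has rational singularities. See \cite{Elk78} or
\cite[Thm.~5.42]{KM98}; the proof uses only duality and Grauert--Riemenschneider
vanishing, and applies to complex spaces. By induction, $X$ and the preimages of
all submanifolds of $B$ have rational singularities.

The morphism $X\to B$ is smooth outside a set of codimension at least two. So
$\alpha:=dh_1\wedge\dots\wedge dh_m\wedge\sigma$ is a reflexive form on $X$, and
it is functorial. Since $dh_i\wedge f^*\alpha=0$ for all $i$, there is a unique
relative $p$-form $\tau$ on $Z$ with
$$
f^*\alpha=dh_1\wedge\dots\wedge dh_m\wedge\tau .
$$
Given $b\in B$, apply Lemma~\ref{lem:res} successively to the functions
$h_i-h_i(b)$. This yields $\tau|_{Z_b}=f_b^*\sigma_b$.

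\subsection{End of proof}

In general, let $\widetilde B\to B$ be a proper surjection obtained by resolving
the components of $B$. Locally, we have $Z=B\times U$ for an open set
$U\subseteq\bC^r$. The coefficients of the forms $f_b^*\sigma_b$ are functions on
the set $B\times U$. By the smooth case, applied after base change, they become
holomorphic on $\widetilde B\times U$. They are therefore continuous on
$B\times U$, and holomorphic on its smooth locus. Since $B\times U$ is weakly
normal, they are holomorphic. This completes the proof of
Theorem~\ref{thm:fam}. \qed

\end{document}
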